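\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\e}{\varepsilon}
\newcommand{\va}{\varphi}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\fin}{{\hfill$\Box$}\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Finite time blow-up for barotropic viscous fluids\\ in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the planar barotropic Navier--Stokes system with constant viscosities and no outer force. For every $\gamma>1$ close enough to $1$, we give strictly increasing pressure laws for which $C^\infty$ data develop a singularity in finite time. These laws equal $\rho^\gamma$ at low densities, and their derivative is everywhere within a relative error $3(\gamma-1)^{1/5}$ of $\gamma\rho^{\gamma-1}$. The data contain a small vacuum disc. It collapses to a point, where the density and the velocity become infinite. Thus global regularity fails in dimension two for general increasing pressures, even for pressures comparable to $\rho^\gamma$. The proof combines a maximum principle for the effective flux with a second order computation showing that oscillations of the sound speed accelerate the collapse. The exact law $\rho^\gamma$ is not covered.
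\end{abstract}

\section{Introduction}
We consider a viscous barotropic gas in two space dimensions:
\begin{equation}
\begin{cases}
\p_t\rho+\dv(\rho u)=0,\\
\p_t(\rho u)+\dv(\rho u\otimes u)-\mu\Delta u-(\lambda+\mu)\n\dv u+\n P(\rho)=0,\\
(\rho,u)_{|t=0}=(\rho_0,u_0).
\end{cases}
\label{NS}
\end{equation}
The unknowns are the density $\rho\geq0$ and the velocity $u$. The viscosities are constants with $\mu>0$ and $\nu=\lambda+2\mu>0$. The domain $\Omega$ is either $\R^2$, with $(\rho,u)\to(\bar\rho,0)$ at infinity for some $\bar\rho>0$, or a disc centred at the origin, with $u=0$ on its boundary.

Local existence for smooth data goes back to Nash \cite{Na}. It was extended to critical Besov spaces by Danchin \cite{Da} and Haspot \cite{Ha}, and to data with vacuum in \cite{SS,CCK}. Solutions are global in dimension one \cite{KS} and for small data \cite{MN,Ho}, and weak solutions exist for large data \cite{Li,Fe}. Continuation criteria single out the density as the quantity to be controlled: see \cite{Ha,SWZ} and, in the plane, \cite{SZ}. They leave open whether this control can actually be lost.

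In dimension three it can. Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS} constructed imploding solutions, and their work was extended in \cite{BCG,CGSS}. These solutions follow self-similar Euler flows along which the viscosity becomes negligible. The inequality on the exponents which ensures this fails in dimension two.

In the plane, smooth solutions are global if the constant $\lambda$ is replaced by $\rho^b$ with $b$ large enough. Vaigant and Kazhikhov \cite{VK} needed $b>3$, and the threshold has since been lowered to $b=1$, see \cite{HL,FJLL,FHL}. For constant viscosities the large data problem has remained open, even for radial flows, see \cite{Ho2} and the recent accounts in \cite{CZZ,XZ}. Vaigant's example of blow-up \cite{Va} uses a singular force. The nonexistence theorems of \cite{Xi,LX} concern compactly supported densities, and rely on Sobolev classes which force the velocity to vanish in the exterior vacuum.

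When $P=\rho^\gamma$, system (\ref{NS}) is invariant under
\begin{equation}
(\rho,u)(t,x)\longrightarrow\big(\ell\rho,\ \ell^{\frac{\gamma-1}2}u\big)\big(\ell^\gamma t,\ \ell^{\frac{\gamma+1}2}x\big),\qquad\ell>0.
\label{scaling}
\end{equation}
We shall produce a singularity at exactly this scale, where inertia, pressure and viscosity all matter. Given $\gamma>1$ and $\omega\in(0,1)$, we consider the laws
\begin{equation}
P(\rho)=\rho^\gamma\exp\big(\e\,h(\log\rho^\gamma)\big),\qquad\e=(\gamma-1)^{1/5},
\label{law}
\end{equation}
where $h$ is any smooth function such that
\begin{equation}
|h|\leq1,\qquad|h'|\leq1,\qquad h=0\ \mbox{ near }-\infty,\qquad h(\theta)=\sin(\omega\theta)\ \mbox{ near }+\infty.
\label{hh}
\end{equation}
Such a law may coincide with $\rho^\gamma$ up to any prescribed density. For small $\e$ it satisfies
$$(1-3\e)\gamma\rho^{\gamma-1}\leq P'(\rho)\leq(1+3\e)\gamma\rho^{\gamma-1}\qquad\mbox{for all }\rho\geq0.$$
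Our main result is the following.

\begin{theorem}
\label{main}
For every small enough $\omega>0$ there is $\gamma_0>1$ with the following property. Let $1<\gamma<\gamma_0$ and let $P$ be given by (\ref{law}) and (\ref{hh}). Let $\mu$, $\lambda$, $\Omega$ and $\bar\rho>0$ be arbitrary as above. Then there exist radially symmetric $C^\infty$ data $(\rho_0,u_0)$, equal to $(\bar\rho,0)$ outside an arbitrarily small disc, whose strong solution has a finite lifespan $T$.

The vacuum set at time $t$ is a disc $\{|x|\leq r_0(t)\}$, and as $t\to T$,
\begin{equation}
\|\rho(t)\|_{L^\infty}\asymp(T-t)^{-\frac1\gamma},\qquad r_0(t)\asymp(T-t)^{\frac{\gamma+1}{2\gamma}},\qquad-\dot r_0(t)\asymp(T-t)^{-\frac{\gamma-1}{2\gamma}}.
\label{rates}
\end{equation}
Outside any neighbourhood of the origin, $\rho$ and $\n u$ remain bounded up to time $T$.
\end{theorem}
Here $f\asymp g$ means that $f/g$ stays between two positive constants.

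\begin{remark}
The laws (\ref{law}) satisfy the condition $P'\asymp\rho^{\gamma-1}$ which is used in the theory of weak solutions \cite{Fe}. By Theorem \ref{main}, no theorem of global regularity holds in the plane under this condition alone. The singularity is interior and involves no force. We know of no published example of this kind in dimension two.
\end{remark}

\begin{remark}
The theorem has two limitations. The laws (\ref{law}) are not convex, and the initial density vanishes on a disc. Both facts are used in the proof. We do not decide whether blow-up occurs for the exact law $\rho^\gamma$, or for positive initial densities. The theorem shows that a proof of regularity for $\rho^\gamma$ which allows vacuum would have to distinguish this law from (\ref{law}).
\end{remark}

We work with the effective flux $\sigma=\nu\,\dv u-P$ of \cite{Ho,Li}. Up to constants, it is the divergence of the variable introduced in \cite{Ha} to uncouple the velocity from the pressure. For radial flows $\sigma$ solves a scalar parabolic equation, so that it can be estimated without any bound on $\n\rho$.

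The mechanism is as follows. For the law $P=\rho$ there is an approximate solution in which the gas moves towards the origin at constant speed, with density proportional to $1/|x|$. This is the converging flow of Noh \cite{No}, placed around a collapsing cavity as in Hunter's inviscid problem \cite{Hu}. At a suitable density, the stress in the gas balances the viscous stress in the cavity.

At a large Mach number $M$ this collapse is almost neutral. Per unit of $\log(1/r_0)$, the Mach number loses $O(1/M)$ because of the geometry, and about $M(\gamma-1)/2$ because the sound speed increases. The oscillation in (\ref{law}) has no mean effect at order $\e$. We show that at order $\e^2$ it produces a gain $\beta\e^2$ with $\beta>0$. Since $\gamma-1=\e^5$, gain and loss balance at $M=2\beta\e^{-3}$, and this balance is stable.

Section \ref{s2} contains the radial equations, the data and the bootstrap assumptions. Section \ref{s3} deals with the mass equation, and Section \ref{s4} with the parabolic equation for $\sigma$. Theorem \ref{main} is proved in Section \ref{s5}. The positivity of $\beta$ is established in the appendix.

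\section{Radial solutions and rescaled unknowns}
\label{s2}
Replacing $(\rho,u)$ by $(\rho,u)(\nu t,\nu x)$, we assume from now on that $\nu=1$.

\subsection{Strong solutions}
A strong solution on $[0,T)$ is a solution such that, for all $T'<T$,
$$\begin{gathered}
\rho-\bar\rho\in C([0,T'];H^1\cap W^{1,4}),\qquad\p_tu\in L^2(0,T';H^1_0),\\
u\in C([0,T'];H^1_0\cap H^2)\cap L^2(0,T';W^{2,4}).
\end{gathered}$$
We use the standard local theory in the following form.

\begin{proposition}
\label{local}
Let $P\in C^1([0,\infty))$, $\rho_0\geq0$ and $(\rho_0-\bar\rho,u_0)\in C_c^\infty(\Omega)$. Assume that $\mu\Delta u_0+(\lambda+\mu)\n\dv u_0-\n P(\rho_0)=\sqrt{\rho_0}\,g$ with $g\in L^2$. Then (\ref{NS}) has a unique maximal strong solution. If its lifespan $T$ is finite, then $\n u$ is unbounded on $[0,T)\times\Omega$.
\end{proposition}
For existence and uniqueness see \cite{SS,CCK}, and for the continuation criterion see \cite{HLX}. The statements of \cite{CCK,HLX} are written in dimension three. Their proofs apply in the plane, for which see also \cite{SZ,Lu}. All the estimates below hold for any radial strong solution with our data, and do not use Proposition \ref{local}.

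\subsection{The mass coordinate}
Let the data be radial, with $\rho_0>0$ exactly outside a closed disc. By uniqueness $\rho=\rho(t,r)$ and $u=-\kappa(t,r)x$, where $r=|x|$. The flow is bi-Lipschitz, so the vacuum set remains a disc of radius $r_0(t)>0$. We set
$$D=\dv u,\qquad\sigma=D-P,\qquad\Gamma=\frac{\rho P'}P=\gamma\big(1+\e h'(\log\rho^\gamma)\big).$$
The eigenvalues of $\n u$ are $-\kappa$ and $D+\kappa$. Moreover $-2\kappa$ is the mean of $D$ over the disc of radius $r$.

Since $u$ is curl free, the momentum equation reads $\rho\dot u=\n\sigma$, with $\dot u=\p_tu+u\cdot\n u$. In the cavity $D$ is therefore independent of $x$. Hence $u=-\kappa_0(t)x$ there, and $\kappa_0=-\dot r_0/r_0$.

Outside the cavity we use the coordinate $m=\int_0^r\rho\,r'dr'$, which is constant along particle paths. From now on the subscript $t$ denotes the derivative at fixed $m$. We have $\dot u=\sigma_mx$ and
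\begin{equation}
\rho_t=-\rho D,\qquad(r^2)_m=\frac2\rho,\qquad(\kappa r^2)_m=-\frac D\rho,\qquad\kappa_t=\kappa^2-\sigma_m.
\label{lag}
\end{equation}
The identities $D_t=\dv\dot u-{\rm tr}(\n u)^2$ and $P_t=-\Gamma PD$ give
\begin{equation}
\sigma_t-\cL\sigma=-(D+\kappa)^2-\kappa^2+\Gamma PD,
\label{flux}
\end{equation}
where
$$\cL f=\dv(f_mx)=\rho(r^2f_m)_m=\rho r^2f_{mm}+2f_m.$$
The boundary conditions are $\sigma=-2\kappa_0$ at $m=0$, and $\sigma_m=0$ on $\p\Omega$. By radial symmetry $\sigma$ is continuous in $(t,x)$. Also $\sigma_t\in L^2_tL^2_x$ and $\sigma_mx\in L^2_tH^1_x$.

\begin{lemma}
\label{comp}
Let $f$ be continuous on $[0,t_1]\times[m_1,m_2]$, with $f\in L^2_tH^1_x$, $f_t\in L^2_tL^2_x$ and $f_mx\in L^2_tH^1_x$. Assume that $f_t-\cL f\leq C_0f$ almost everywhere on $\{f>0\}$, for some constant $C_0$. If $f\leq0$ at $t=0$, $m=m_1$ and $m=m_2$, then $f\leq0$. The condition at $m_2$ may be replaced by $f_m=0$ on $\p\Omega$. If $m_2=\infty$, it may be replaced by the requirement that $f$ be a negative function of $t$ plus a function of $L^\infty_tH^1_x$.
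\end{lemma}
{\bf Proof.} We have $\int f_+\cL f\,dx=-\int_{f>0}\rho r^2f_m^2\,dx\leq0$. Hence
$$\frac d{dt}\int f_+^2\,dx\leq(2C_0+\|D\|_{L^\infty})\int f_+^2\,dx,$$
and Gronwall's lemma applies. \fin

\subsection{The linear profile}
The next lemma, proved in the appendix, describes the response of the gas to the oscillation of the pressure law. We set $\va(\eta)=e^{-\eta^2/2}$.

\begin{lemma}
\label{profile}
There are smooth functions $S_1(s,\eta)$ and $V_1(s,\eta)$ on $\R\times[0,\infty)$, $2\pi/\omega$-periodic in $s$, such that $S_1(s,0)=0$ and
$$(\p_s+\eta\p_\eta-\p_\eta^2)S_1=-\omega\cos\omega s,\qquad(\p_s+\eta\p_\eta+1)V_1=S_1+\sin\omega s.$$
For $f=S_1$ and $f=V_1$, the functions $f$, $\p_sf$, $(1+\eta)\p_\eta f$ and $\p_\eta^2f$ are bounded. If $\omega>0$ is small enough, the periodic function
$$G(s)=\int_0^\infty\va''\,V_1\,(S_1-\omega\cos\omega s)\,d\eta$$
has a positive mean value $\beta$.
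\end{lemma}
We fix such an $\omega$ and set
$$M=2\beta\e^{-3},\qquad\xi_0=M^{-2}.$$

\subsection{Construction of the data}
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$, to $e^{-1/t}$ for small $t>0$, and to $1$ on $[1,\infty)$. For small $\tau_0>0$ we put
$$R_0=M\tau_0^{\frac{\gamma+1}{2\gamma}},\qquad K_0(m)=(\tau_0+m/M^2)^{-1}.$$
We define a radial density $\rho^\flat$, its mass function $m(r)$ and a radial field $u^\flat$ by
$$\begin{gathered}
m(0)=0,\qquad m'=r\rho^\flat,\qquad\rho^\flat=\vartheta\big(M^6(r/R_0-1)\big)K_0(m)^{1/\gamma},\\
\dv u^\flat=P(\rho^\flat)-2K_0(m).
\end{gathered}$$
Given a small $r_*>0$, the data are
$$(\rho_0-\bar\rho,u_0)=\chi(|x|/r_*)\,(\rho^\flat-\bar\rho,u^\flat).$$
They are $C^\infty$, and $r_0(0)=R_0$. For $r\leq r_*$ we have $\sigma=-2K_0(m)$ at $t=0$. So $\n\sigma$ is $\rho_0$ times a bounded field, and Proposition \ref{local} applies.

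Integrating $(r^2)_m=2/\rho^\flat$, we see that $K_0\leq(3M^2/r^2)^{\gamma/(\gamma+1)}$. We also see that, as $\tau_0\to0$, $K_0$ tends locally uniformly in $r>0$ to a positive multiple of $r^{-2\gamma/(\gamma+1)}$. Hence we can fix $m_*>0$, independent of small $\tau_0$, with the following properties:
\begin{itemize}
\item the set $\{m\leq2m_*\}$ lies initially in $\{r\leq r_*\}$;
\item $h(\theta)=\sin\omega\theta$ for $\theta\geq\log(M^2/20m_*)$;
\item on $\{m\geq m_*\}$, the initial values of $\rho$, $1/\rho$, $1/r$ and $\sigma$ are bounded independently of $\tau_0$.
\end{itemize}
We fix a constant $B$, independent of $\tau_0$, which is larger than $3M^2/m_*$, than $P(\bar\rho)$, and than the initial values of $|\sigma|$ on $\{m\geq m_*\}$.

\subsection{The rescaled unknowns}
We define a time scale $\tau(t)$ by the linear equation
$$\dot\tau=1-2\kappa_0\tau,\qquad\tau(0)=\tau_0.$$
It remains positive as long as the solution exists. We set $z=\tau\kappa_0-1$, so that $\dot\tau=-1-2z$. We also set
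$$K=\frac1{\tau+m/M^2},\qquad y=\frac{mK}{M^2}=1-\tau K\in[0,1),\qquad\xi=My.$$
These functions satisfy
\begin{equation}
K_t=(1+2z)K^2,\quad K_m=-\frac{K^2}{M^2},\quad\xi_t=(1+2z)K\xi,\quad\xi_m=\frac{(1-y)K}M.
\label{Kxi}
\end{equation}
The rescaled unknowns are
$$\begin{gathered}
S=\frac\sigma K+2,\qquad p=\frac PK,\qquad e=\frac DK=S+p-2,\qquad k=\frac\kappa K,\\
V=\frac{K^{1/\gamma}}\rho,\qquad b=\frac{r^2K^{1+1/\gamma}}{M^2},\qquad A(t)=b_{|m=0}=\frac{r_0^2}{M^2\tau^{1+1/\gamma}}.
\end{gathered}$$
We expect $S\approx0$, $e\approx-1$ and $p,k,V,b\approx1$. The Mach number at the edge of the cavity is then about $M\sqrt A$. Note that
\begin{equation}
p=V^{-\gamma}\exp\big(\e h(\log K-\gamma\log V)\big),\qquad S_{|m=0}=-2z.
\label{pV}
\end{equation}

At $t=0$ we have $z=0$, $A=1$, and $S=0$ for $m\leq2m_*$. Let $m_0$ be the mass contained initially in $\{r\leq(1+M^{-6})R_0\}$. The function $V(0,\cdot)$ is nonincreasing on $(0,m_*]$ and equals $1$ on $[m_0,m_*]$. Therefore, for $m\leq m_0$,
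\begin{equation}
m\,V(0,m)\leq\int_0^{m_0}V(0,m')\,dm'\leq2M^{-4}\tau_0.
\label{thin}
\end{equation}

Let $\Lambda\geq1$ be a constant, to be fixed in Proposition \ref{unif}. We introduce the weights
$$\Phi_\theta=(1+\xi)^\theta e^{\Lambda y}\quad\big(\theta=\tfrac14,\tfrac12\big),\qquad\Phi=\Phi_{1/4}.$$
Until the last subsection of Section \ref{s5}, we assume that on some interval $[0,t_1]$:
$$\begin{aligned}
&({\cal H}_1)&&|A-1|\leq\e^{1/4}\quad\mbox{and}\quad M|z|\leq1,\\
&({\cal H}_2)&&|S|\leq\Lambda\e\Phi\quad\mbox{for }m\leq m_*,\\
&({\cal H}_3)&&|\sigma|\leq2B\quad\mbox{for }m\geq m_*.
\end{aligned}$$

The parameters are chosen in the order $\omega$, $\Lambda$, $\e$, $m_*$, $\tau_0$. The letter $C$ and the symbol $O(\cdot)$ refer to constants depending only on $\omega$. They do not depend on $\Lambda$ until $\Lambda$ has been fixed. We write $o(1)$ for a quantity which tends to $0$ with $\e$, for fixed $\Lambda$. The constants $B',B_1,B_2,\dots$ may depend on everything except $\tau_0$.

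Since $\xi\leq M$, we have $\Lambda\e\Phi\leq C\Lambda e^\Lambda\e^{1/4}=o(1)$. By $({\cal H}_1)$ we have $\dot\tau\leq-\frac12$, so $t_1\leq2\tau_0$. Moreover $\xi$ and $\Phi_\theta$ are nondecreasing both in $t$ and in $m$.

\section{The mass conservation equation}
\label{s3}
The density vanishes continuously at the edge of the cavity, so $V$ is large in a layer near $m=0$. We show that this layer stays inside $\{\xi\leq\xi_0\}$, and we estimate the other unknowns in terms of $S$.

\begin{proposition}
\label{mass}
For $m\leq m_*$ we have $p\leq2$, $V\geq\frac13$, $|e|\leq3$, $b=1+o(1)$ and
\begin{gather}
\int_0^{2\xi_0}V\,d\xi\leq CM^{-2},\label{layer}\\
|p-1|+|V-1|+|e+1|\leq C\Lambda\e\Phi\qquad\mbox{if }\xi\geq\xi_0,\label{dens}\\
|b-A|\leq C\,\frac{1+\xi}M,\qquad|k-1|\leq C\Big(\frac1M+\e^{1/4}y+\Lambda\e y\Phi\Big).\label{geom}
\end{gather}
For $m\geq m_*$, the quantities $\rho$, $1/\rho$, $1/r$, $|D|$ and $|\kappa|$ are bounded by a constant $B'$.
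\end{proposition}
{\bf Proof.} {\it First step: the layer.} Set $j=\Gamma S-(\Gamma-1)+2z$, so that $|j|\leq C\Lambda\e\Phi=o(1)$. From $P_t=-\Gamma PD$ and (\ref{Kxi}) we get
\begin{equation}
p_t=Kp\,\big(\Gamma(1-p)-j\big).
\label{ode}
\end{equation}
Hence $p\leq2$, which gives $V\geq\frac13$ and $|e|\leq3$. It follows that $|D|+|\kappa|\leq C/\tau$ for $m\leq m_*$.

Equation (\ref{ode}) also shows that $p_t\geq Kp/4$ when $p\leq\frac12$. So for each $(t,m)$ there are two cases. In the first, $p\geq\frac12$ and $V\leq3$. In the second, $p<\frac12$ on the whole of $[0,t]$. Then $m\leq m_0$ and
$$\int_0^tP\,dt'=\int_0^tKp\,dt'\leq2.$$

In the second case, assume that $\xi(t,m)\leq1/M$. We integrate the momentum equation in time and in mass, as in \cite{KS}. The last identity in (\ref{lag}) gives
$$\Big|\int_0^t\big(\sigma(t',m)-\sigma(t',0)\big)dt'\Big|=\Big|\int_0^t\!\!\int_0^m\kappa^2-\Big[\int_0^m\kappa\Big]_0^t\Big|\leq\frac{Cm}{\tau(t)}\leq C.$$
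Now $(\log\rho)_t=-\sigma-P$ and $\sigma(t,0)=2\dot r_0/r_0$. Therefore
$$\frac1{\rho(t,m)}\leq\frac C{\rho(0,m)}\,\frac{r_0(t)^2}{R_0^2}.$$
By $({\cal H}_1)$ this implies $V(t,m)\leq CV(0,m)\tau/\tau_0$. In both cases,
$$V(t,m)\leq3+C\frac\tau{\tau_0}V(0,m){\bf1}_{m\leq m_0}\qquad\mbox{if }\xi\leq1/M.$$
We have $\xi\leq m/(M\tau)$ and $\xi_m\leq1/(M\tau)$. So (\ref{thin}) yields (\ref{layer}), and also
\begin{equation}
V\leq3+CM^{-5}\xi^{-1}\qquad\mbox{if }\xi\leq1/M.
\label{point}
\end{equation}

{\it Second step: proof of (\ref{dens}).} By (\ref{ode}), $q=1/p-1$ solves $q_t+K(\Gamma-j)q=Kj$. Since $\Phi$ is nondecreasing in time, (\ref{Kxi}) gives, for $t'\leq t$,
$$|q(t)|\leq\Big(\frac{\xi(t')}{\xi(t)}\Big)^{1/2}|q(t')|+C\Lambda\e\Phi(t).$$
If $\xi(0,m)\geq M^{-4}$, then $m>m_0$ by (\ref{thin}), so $|q(0)|\leq C\e$ and we take $t'=0$. Otherwise we take for $t'$ the time at which $\xi=M^{-4}$. Then $|q(t')|\leq C$ by (\ref{point}), and the first term is at most $C/M$ when $\xi(t)\geq\xi_0$. With (\ref{pV}), this proves (\ref{dens}).

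{\it Third step: proof of (\ref{geom}).} We integrate the second and third identities of (\ref{lag}) in $m$:
$$\begin{aligned}
b-1&=(1-y)^{1+1/\gamma}(A-1)+\int_0^m\big(2V-1-\tfrac1\gamma\big)\,d\mu_1,\\
kb-1&=(1-y)^{1/\gamma}\big((1+z)A-1\big)-\int_0^m\big(eV+\tfrac1\gamma\big)\,d\mu_2.
\end{aligned}$$
Here, with $K=K(t,m)$ and $K'=K(t,m')\geq K$,
$$d\mu_1=M^{-2}K^{1+1/\gamma}K'^{-1/\gamma}dm',\qquad d\mu_2=M^{-2}K^{1/\gamma}K'^{1-1/\gamma}dm'.$$
Both measures have total mass at most $2y$. On the layer $\{\xi'\leq\xi_0\}$ they are at most $2\,d\xi'/M$. By (\ref{layer}) and (\ref{dens}), both integrals are $O(\Lambda\e y\Phi+M^{-3})$. This gives the bounds on $b$. Subtracting the two identities, we find
$$b(k-1)=(1-y)^{1/\gamma}\big(zA+y(A-1)\big)+O(\Lambda\e y\Phi+M^{-3}),$$
which gives the bound on $k$.

{\it Fourth step: the outer region.} For $m\geq m_*$ we have $|\rho_t|\leq\rho\,(2B+P)$ and $t\leq2\tau_0$. If $\tau_0$ is small, $\rho$ therefore stays within a factor $2$ of its initial value, and $D$ is bounded. At $m=m_*$, the quantities $r$, $1/r$ and $\kappa$ are bounded, by the estimates on $b$ and $k$. The third identity in (\ref{lag}) then bounds $\kappa$ for all $m\geq m_*$. \fin

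\section{Estimates for the parabolic equation of the flux}
\label{s4}
We set
$$\cN Z=K^{-1}Z_t-K^{-2}\cL(KZ)+(e+1)Z.$$
Inserting $\sigma=K(S-2)$ in (\ref{flux}), we obtain
$$K^{-1}S_t-K^{-2}\cL(KS)=-(e+k)^2-k^2+\Gamma pe-(1+2z)(S-2)-2K^{-2}\cL K.$$
Since $S-2=e-p$, we have the identity
$$-(e+k)^2-k^2+pe-(S-2)=-(e+1)S-2(k-1)(e+k+1).$$
Thus
\begin{equation}
\cN S=(\Gamma-1)pe-2(k-1)(e+k+1)-2z(S-2)-2K^{-2}\cL K.
\label{eqS}
\end{equation}
Lemma \ref{comp}, applied to $f=KZ$, gives a comparison principle for $\cN$.

For a function $Z$ of $(t,\xi)$, we compute from (\ref{Kxi}) and $\rho r^2K/M^2=b/V$ that
\begin{equation}
\begin{aligned}
K^{-2}\cL(KZ)={}&\frac bV\Big((1-y)^2Z_{\xi\xi}-\frac{4(1-y)}MZ_\xi+\frac2{M^2}Z\Big)\\
&+\frac{2(1-y)}MZ_\xi-\frac2{M^2}Z.
\end{aligned}
\label{LKZ}
\end{equation}
For $m\leq m_*$ we have $b/V\leq C$, and in particular $K^{-2}\cL K=O(M^{-2})$.

\subsection{A barrier}
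\begin{lemma}
\label{barrier}
For $\theta=\frac14,\frac12$ there is a function $\widetilde\Phi_\theta$, equal to $\Phi_\theta$ for $\xi\geq2\xi_0$, such that $\frac12\Phi_\theta\leq\widetilde\Phi_\theta\leq\Phi_\theta$ and
$$\cN\widetilde\Phi_\theta\geq\frac1{30}\big(1+\Lambda y+M{\bf1}_{\xi\leq\xi_0}\big)\Phi_\theta\qquad\mbox{for }m\leq m_*.$$
\end{lemma}
{\bf Proof.} By (\ref{Kxi}) and (\ref{LKZ}),
$$\frac{\cN\Phi_\theta}{\Phi_\theta}=(1+2z)\Big(\frac{\theta\xi}{1+\xi}+\Lambda y\Big)+\frac bV\,\frac{\theta(1-\theta)(1-y)^2}{(1+\xi)^2}+e+1+o(1).$$
For $\xi\geq\xi_0$ we have $b/V=1+o(1)$ and $e+1=o(1)$. So the right-hand side is at least $\frac3{64}+\frac12\Lambda y-o(1)$, as one sees by treating $\xi\leq1$ and $\xi\geq1$ separately. In the layer it is at least $-C$.

To correct this we introduce
$$\Theta=-\frac1K\int_m^\infty\frac1{r^2}\int_{m'}^\infty\frac{K^2}\rho\,\chi(\xi/\xi_0)\,dm''\,dm'.$$
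This function is nonpositive, vanishes for $\xi\geq2\xi_0$, and solves $-\cL(K\Theta)=K^2\chi(\xi/\xi_0)$. By (\ref{layer}),
$$|\Theta|\leq C\xi_0\int_0^{2\xi_0}V\,d\xi\leq CM^{-4}.$$
On its support, the logarithmic time derivatives of $K$, $r$, $\rho$ and $\xi$ are $O(K)$. Hence $|\Theta_t|\leq CKM^{-4}$, and $\cN\Theta=\chi(\xi/\xi_0)+O(M^{-4})$. The function $\widetilde\Phi_\theta=\Phi_\theta+M\Theta$ has the required properties. \fin

\subsection{Uniform bounds}
\begin{proposition}
\label{unif}
There is $\Lambda$, depending only on $\omega$, such that for $\e$ and then $\tau_0$ small enough,
$$|S|\leq\tfrac12\Lambda\e\Phi\quad\mbox{for }m\leq m_*,\qquad|\sigma|\leq\tfrac32B\quad\mbox{for }m\geq m_*.$$
\end{proposition}
{\bf Proof.} We have $\e^{1/4}y\leq\e^{1/4}(\xi/M)^{1/4}\leq C\e\Phi$. So (\ref{eqS}) and (\ref{geom}) give
$$|\cN S|\leq C_1\e\,(1+\Lambda y)\Phi\qquad\mbox{for }m\leq m_*,$$
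where $C_1$ does not depend on $\Lambda$. We fix $\Lambda=120(C_1+1)$. On $0\leq m\leq2m_*$ we consider
$$\overline S=\tfrac14\Lambda\e\widetilde\Phi_{1/4}+B_1(m-m_*)_+^2+B_2t.$$
We choose $B_1$ so that $\overline S\geq|S|$ at $m=2m_*$, which is possible by $({\cal H}_3)$. The same inequality holds at $t=0$, where $S=0$, and at $m=0$, where $|S|\leq2/M$.

On $[m_*,2m_*]$, the functions $K$ and $1/K$ are bounded independently of $\tau_0$. By the last assertion of Proposition \ref{mass}, so are $\cN S$ and the images under $\cN$ of the first two terms of $\overline S$. Since $\cN t\geq1/(2K)$ there for small $\tau_0$, we can choose $B_2$ so that $\cN\overline S\geq|\cN S|$ on this interval.

On $[0,m_*]$ we have $\cN(B_2t)\geq-CB_2\tau_0\geq-\e$ for small $\tau_0$. Lemma \ref{barrier} then gives $\cN\overline S\geq|\cN S|$ there as well. By comparison $|S|\leq\overline S$, which implies the first bound.

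For $m\geq m_*$, the right-hand side of (\ref{flux}) is bounded by a constant $B_3$. At $m=m_*$ we have $|\sigma|\leq3K\leq B$. Lemma \ref{comp}, applied to $\pm\sigma-B-B_3t$, gives the second bound for small $\tau_0$. \fin

From now on $\Lambda$ is fixed and is absorbed in the constants.

\subsection{The first order expansion}
We introduce
$$s=\log\frac1\tau,\qquad s_0=\log\frac1{\tau_0},\qquad\eta=\frac\xi{\sqrt A},\qquad\delta(s)=\e^{1/2}+e^{-(s-s_0)/90}.$$
From the definition of $A$ and $\gamma=1+\e^5$,
\begin{equation}
\frac{d\log A}{ds}=1+\frac1\gamma-\frac{2(1+z)}{1+2z}=2z-\e^5+O(M^{-2}).
\label{eqA}
\end{equation}
In the region $\{y\leq\frac12\}$, which lies in $\{m<m_*\}$ for small $\tau_0$, any function $f$ of $(s,\eta)$ therefore satisfies
\begin{equation}
K^{-1}f_t=\frac{1+2z}{1-y}\,\p_sf+\big(1+O(M^{-1})\big)\,\eta\p_\eta f.
\label{chain}
\end{equation}

\begin{proposition}
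\label{fine}
For $\xi_0\leq\xi\leq M/2$ we have
\begin{gather}
|S-\e S_1(s,\eta)|\leq C\e\,\delta(s)(1+\xi)^{1/2},\label{S1}\\
|V-1-\e V_1(s,\eta)|\leq C\e\big(\delta(s)(1+\xi)^{1/2}+M^{-1}\xi^{-1/2}\big),\label{V1}\\
pV=e^{\e\sin\omega s}-\e\omega\cos(\omega s)\,(V-1)+O(\e^3\Phi^2+\e y).\label{Taylor}
\end{gather}
\end{proposition}
{\bf Proof.} In this region,
$$\log\rho^\gamma=s+\log(1-y)-\gamma\log V=s-(V-1)+O(\e^2\Phi^2+y).$$
By the choice of $m_*$, $h$ coincides with $\sin(\omega\,\cdot)$ at these values. So (\ref{Taylor}) follows from (\ref{pV}) and Taylor's formula. In the same way, (\ref{eqS}) and Proposition \ref{mass} give, for $y\leq\frac12$,
$$\cN S=-\e\omega\cos\omega s+O\big(\e^2\Phi+y+M^{-1}+\e{\bf1}_{\xi\leq\xi_0}\big).$$
Outside the layer we have $b/(AV)=1+O(\e\Phi+y+M^{-1})$. By (\ref{LKZ}), (\ref{chain}) and Lemma \ref{profile}, $\cN(\e S_1)$ satisfies the same formula as $\cN S$. Since $y\leq(\xi/M)^{1/2}\leq C\e^{3/2}\xi^{1/2}$, we obtain
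$$|\cN(S-\e S_1)|\leq C\e^{3/2}\big(1+M{\bf1}_{\xi\leq\xi_0}\big)\Phi_{1/2}\qquad\mbox{for }y\leq\tfrac12.$$

We compare $\pm(S-\e S_1)$ with $C_2\e\,\delta(s)\widetilde\Phi_{1/2}$ on $[0,m_*]$. For $y\leq\frac12$ we have $K^{-1}s_t\leq3$, so Lemma \ref{barrier} gives
$$\cN\big(e^{-(s-s_0)/90}\widetilde\Phi_{1/2}\big)\geq0.$$
Hence the comparison function is a supersolution in this region when $C_2$ is large. For large $C_2$ it also exceeds $|S-\e S_1|$ at $t=0$ and at $m=0$. The same is true on $\{y\geq\frac12\}$, where $\e^{3/2}\xi^{1/2}$ is bounded from below. Lemma \ref{comp} gives (\ref{S1}).

Next, the mass equation reads $K^{-1}V_t=V\big(e+(1+2z)/\gamma\big)$. Outside the layer this becomes
$$K^{-1}V_t+(V-1)=S+(pV-1)+(V-1)S+O(M^{-1}).$$
By (\ref{chain}), (\ref{S1}) and (\ref{Taylor}), the function $Z=V-1-\e V_1$ satisfies
$$|K^{-1}Z_t+Z|\leq C\e\,\delta(s)(1+\xi)^{1/2}\qquad\mbox{for }\xi_0\leq\xi\leq M/2.$$
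We integrate at fixed $m$, starting either from $t=0$ or from the time at which $\xi=\xi_0$. At that time $|Z|\leq C\e$. Moreover $K\,dt\geq\frac13ds$ and $K\,dt\geq\frac12d\log\xi$. This gives (\ref{V1}). \fin

\section{The proof of Theorem \ref{main}}
\label{s5}
\subsection{Strategy of the proof}
Proposition \ref{unif} improves $({\cal H}_2)$ and $({\cal H}_3)$. It remains to improve $({\cal H}_1)$, that is, to keep the Mach number close to $M$. This requires the mean acceleration of the gas at order $\e^2$, whereas Proposition \ref{fine} describes the solution only at order $\e$. We therefore test the momentum equation against $\eta\va(\eta)$. With this weight the linear terms cancel, and only products of first order terms remain.

\subsection{The motion of the cavity}
Let $\Psi=M(1-k)$ and
$$J(s)=\int_0^\infty\chi(8\eta/M)\,\eta\va(\eta)\,\Psi\,d\eta.$$

\begin{proposition}
\label{drift}
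We have
\begin{equation}
J=-Mz+O(\e^{1/4}),\qquad\frac{dJ}{ds}=Mz-\frac{\e^2}{\sqrt A}\,G(s)+O\big(\e^2\delta(s)\big).
\label{eqJ}
\end{equation}
\end{proposition}
{\bf Proof.} All the integrals below are taken over $0\leq\eta\leq M/4$, where $y\leq\frac12$. The errors due to the cut-off and to the tails of $\va$ are exponentially small in $M$, and we include them in $O(M^{-1})$.

By (\ref{geom}), $|\Psi|\leq C(1+\eta)$. At $\eta=0$ we have $\Psi=-Mz$. From (\ref{lag}) and (\ref{Kxi}) we get the exact identities
$$\begin{gathered}
(1-y)\Psi_\xi=\frac Vb(e+2k)-k,\\
K^{-1}\Psi_t=k\Psi+2Mzk+(1-y)S_\xi+\frac{2-S}M.
\end{gathered}$$
Set ${\cal R}=(1+\eta)^2(1+V)/M$. Using (\ref{geom}) and (\ref{chain}), we rewrite them in the variables $(s,\eta)$:
\begin{gather}
\p_\eta\Psi=\frac{V(S+p)}{\sqrt A}-\sqrt A+O({\cal R}),\label{Psi1}\\
\p_s\Psi+\eta\p_\eta\Psi-\Psi=2Mz+\frac{(1-y)^2}{(1+2z)\sqrt A}\,\p_\eta S+O({\cal R}).\label{Psi2}
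\end{gather}
By (\ref{layer}) and (\ref{dens}), the integral of ${\cal R}$ against any polynomial multiple of $\va$ is $O(M^{-1})$.

We shall use
$$\va'=-\eta\va,\qquad\va''=(\eta^2-1)\va,\qquad\int_0^\infty\eta\va\,d\eta=1,\qquad\int_0^\infty\va''\,d\eta=0.$$
An integration by parts gives
$$J=-Mz+\int\va\,\p_\eta\Psi\,d\eta+O(M^{-1}).$$
With (\ref{Psi1}), $({\cal H}_1)$, $({\cal H}_2)$ and Proposition \ref{mass}, this proves the first formula. It also shows that
$$\int\eta\va\,(\eta\p_\eta\Psi-\Psi)\,d\eta=Mz+\int\va''\p_\eta\Psi\,d\eta+O(M^{-1}).$$

We now multiply (\ref{Psi2}) by $\chi(8\eta/M)\eta\va$ and integrate the term in $\p_\eta S$ by parts. There is no boundary term, because the weight vanishes at $\eta=0$. We obtain
$$\begin{aligned}
\frac{dJ}{ds}&=Mz+\int\va''\Big(\frac S{\sqrt A}-\p_\eta\Psi\Big)d\eta+O(M^{-1})\\
&=Mz-\frac1{\sqrt A}\int\va''\big((V-1)S+pV\big)\,d\eta+O(M^{-1}).
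\end{aligned}$$
The layer contributes $O(M^{-2})$ to the last integral, by (\ref{layer}). Elsewhere we insert (\ref{Taylor}). The term $e^{\e\sin\omega s}$ does not depend on $\eta$, so it drops out. The integral is therefore
$$\int_{\xi\geq\xi_0}\va''\,(V-1)\,(S-\e\omega\cos\omega s)\,d\eta+O(\e^3).$$
By (\ref{S1}) and (\ref{V1}), this equals $\e^2G(s)+O(\e^2\delta(s))$. \fin

\subsection{Control of the Mach number}
By (\ref{eqJ}) we have $\frac{dJ}{ds}+J=O(\e^{1/4})$. Also $J(s_0)=O(\e^{1/4})$, since $z(0)=0$. Hence
\begin{equation}
|J|+M|z|\leq C\e^{1/4}.
\label{zfin}
\end{equation}

We next combine (\ref{eqA}) and (\ref{eqJ}) so as to eliminate $z$. Since $2\e^2/M=\e^5/\beta$,
$$\frac d{ds}\Big(\log A-\frac{2J}M\Big)=\e^5\Big(\frac{G(s)}{\beta\sqrt A}-1+O(\delta(s))\Big).$$
Because $\beta$ is the mean of $G$, the function $\widetilde G(s)=\int_{s_0}^s(G/\beta-1)\,ds'$ is bounded. We set
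$$Y=\log A-\frac{2J}M-\frac{\e^5}{\sqrt A}\,\widetilde G.$$
Then $Y=\log A+O(M^{-1})$. As $dA/ds=O(M^{-1})$, we find
$$\frac{dY}{ds}=\e^5\big(A^{-1/2}-1+O(\delta(s))\big).$$
By $({\cal H}_1)$ we have $A^{-1/2}-1=-\frac12Y+O(\e^{1/2})$. Thus
$$\Big|\frac{dY}{ds}+\frac{\e^5}2Y\Big|\leq C\e^5\big(\e^{1/2}+e^{-(s-s_0)/90}\big).$$
Since $Y(s_0)=O(M^{-1})$, this gives $|Y|\leq C\e^{1/2}$, and so
\begin{equation}
|A-1|\leq C\e^{1/2}.
\label{Afin}
\end{equation}

\subsection{Conclusion}
Let $T$ be the lifespan of the solution. The conditions $({\cal H}_1)$, $({\cal H}_2)$ and $({\cal H}_3)$ hold strictly at $t=0$, and they involve quantities which are continuous in time. If they hold on $[0,t_1]$, then they hold strictly there, by Proposition \ref{unif}, (\ref{zfin}) and (\ref{Afin}). For this we need $\e$ to be small in terms of $\omega$ only, which defines $\gamma_0$, and then $\tau_0$ to be small. By continuity they hold on all of $[0,T)$.

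Since $\tau>0$ and $\dot\tau=-1+O(M^{-1})$, we get $T\leq2\tau_0$. By Proposition \ref{mass}, $\n u$ is bounded on $\{m\geq m_*\}$, and $|\n u|\leq C/\tau$ elsewhere. Proposition \ref{local} then forces $\tau(t)\to0$ as $t\to T$. Hence $\tau\asymp T-t$.

The last two estimates in (\ref{rates}) follow from
$$r_0=M\sqrt A\,\tau^{\frac{\gamma+1}{2\gamma}},\qquad-\dot r_0=(1+z)\,\frac{r_0}\tau.$$
For $m\leq m_*$ we have $\rho=K^{1/\gamma}/V\leq3\tau^{-1/\gamma}$. At $\xi=1$ we have $\rho=(1+o(1))\tau^{-1/\gamma}$. This gives the first estimate in (\ref{rates}).

Finally, $b\leq2$ implies $K\leq C(M/r)^{2\gamma/(\gamma+1)}$. In the cavity and for $m\leq m_*$ we therefore have
$$\rho^\gamma+|\n u|\leq C\,(M/|x|)^{\frac{2\gamma}{\gamma+1}}.$$
Together with the bounds for $m\geq m_*$, this shows that the solution stays bounded away from the origin in the sense stated. Theorem \ref{main} is proved. \fin

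\section{Appendix}
We prove Lemma \ref{profile}.

\subsection*{Construction of the profile}
We define
$$H(\eta)=c_\omega\int_0^\infty\zeta^{i\omega}(\zeta+\eta)e^{-\zeta^2/2-\zeta\eta}\,d\zeta,\qquad W(\eta)=\int_0^1t^{i\omega}H(t\eta)\,dt,$$
where $c_\omega$ is chosen so that $H(0)=1$. This is possible because $\int_0^\infty\zeta^{1+i\omega}e^{-\zeta^2/2}d\zeta$ is a nonzero multiple of a value of Euler's Gamma function. Note that $c_0=1$.

The function $(\zeta+\eta)e^{-\zeta^2/2-\zeta\eta}$ has integral $1$ in $\zeta$, so $H$ is bounded. Differentiating and integrating by parts, we find
\begin{equation}
H'(\eta)=-i\omega c_\omega\int_0^\infty\zeta^{i\omega}e^{-\zeta^2/2-\zeta\eta}\,d\zeta.
\label{Hp}
\end{equation}
Hence $(1+\eta)H'$ and $H''$ are bounded, and
$$H''-\eta H'=i\omega H,\qquad\eta W'+(1+i\omega)W=H.$$
It follows that $W$, $(1+\eta)W'$ and $W''$ are bounded as well. The functions
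$$S_1={\rm Im}\big(e^{i\omega s}(H-1)\big),\qquad V_1={\rm Im}\big(e^{i\omega s}W\big)$$
satisfy the equations and the bounds of Lemma \ref{profile}. The mean of $G$ is
\begin{equation}
\beta=\frac12\int_0^\infty\va''\,{\rm Re}\big(\overline W\,(H-1-i\omega)\big)\,d\eta.
\label{beta}
\end{equation}

\subsection*{The sign of $\beta$}
We introduce
$$R(\eta)=\int_0^\infty e^{-\zeta^2/2-\zeta\eta}d\zeta=\frac1{\va(\eta)}\int_\eta^\infty\va,\qquad g(\eta)=\int_0^\eta R,\qquad g_*(\eta)=\int_0^1g(t\eta)\,dt.$$
The function $R$ is positive and decreasing, and $\eta R<1$. We expand $H$ and $W$ in powers of $i\omega$. By (\ref{Hp}),
$$\begin{gathered}
H=1-i\omega g-\omega^2H_2+O\big(\omega^3(1+\eta)\big),\\
W=1-i\omega(1+g_*)+O\big(\omega^2(1+\eta)\big).
\end{gathered}$$
Here $H_2$ is real, $H_2'$ is bounded, and $H_2''-\eta H_2'=-g$. Therefore $\va H_2'=\int_\eta^\infty\va g$. Inserting these expansions in (\ref{beta}) and integrating by parts, we get
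$$\beta=\frac{\omega^2}2(I_1-I_2)+O(\omega^3),$$
where
$$I_1=\int_0^\infty\eta\va\,\big[(1+g_*)(1+g)\big]'d\eta,\qquad I_2=\int_0^\infty\eta\va H_2'\,d\eta=\frac12\int_0^\infty\eta^2\va g\,d\eta.$$

Since $g$ is concave and $g(0)=0$, we have $g_*\geq g/2$. Since $R$ is decreasing, $g_*'=\int_0^1tR(t\eta)\,dt\geq R/2$. Hence
$$I_1\geq\int_0^\infty\eta\va R\,\Big(\frac32+g\Big)d\eta.$$
For $I_2$ we use $\va=-(\va R)'$, integrate by parts, and use $\eta R<1$:
$$I_2=\int_0^\infty\eta\va R\,\Big(g+\frac{\eta R}2\Big)d\eta\leq\int_0^\infty\eta\va R\,\Big(g+\frac12\Big)d\eta.$$
Consequently
$$I_1-I_2\geq\int_0^\infty\eta\va R\,d\eta=\frac12\sqrt{\frac\pi2},$$
and $\beta>0$ for all small $\omega>0$. \fin

\begin{thebibliography}{99}
\bibitem{BCG} T. Buckmaster, G. Cao-Labora and J. G\'omez-Serrano, Smooth imploding solutions for 3D compressible fluids, Forum Math. Pi 13 (2025).
\bibitem{CGSS} G. Cao-Labora, J. G\'omez-Serrano, J. Shi and G. Staffilani, Non-radial implosion for compressible Euler and Navier--Stokes in $\mathbb T^3$ and $\R^3$, arXiv:2310.05325.
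\bibitem{CZZ} G.-Q. G. Chen, J. Zhang and S. Zhu, Global regular solutions of the compressible Navier--Stokes equations with nonlinear density-dependent viscosities and large initial data of spherical symmetry, arXiv:2605.17121.
\bibitem{CCK} Y. Cho, H. J. Choe and H. Kim, Unique solvability of the initial boundary value problems for compressible viscous fluids, J. Math. Pures Appl. 83 (2004).
\bibitem{Da} R. Danchin, Well-posedness in critical spaces for barotropic viscous fluids with truly not constant density, Comm. Partial Differential Equations 32 (2007).
\bibitem{FHL} J. Fan, X. Huang and M. Lei, Global strong solvability of the two-dimensional compressible Navier--Stokes equations for large initial data, arXiv:2611.29893.
\bibitem{FJLL} X. Fan, S. Jiang, J. Li and B. L\"u, Global strong solutions and large-time behavior for the two-dimensional compressible flow with general bulk viscosity, arXiv:2611.20577.
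\bibitem{Fe} E. Feireisl, {\it Dynamics of viscous compressible fluids}, Oxford University Press, 2004.
\bibitem{Ha} B. Haspot, Well-posedness in critical spaces for barotropic viscous fluids, arXiv:0903.0533.
\bibitem{Ho2} D. Hoff, Spherically symmetric solutions of the Navier--Stokes equations for compressible, isothermal flow with large, discontinuous initial data, Indiana Univ. Math. J. 41 (1992).
\bibitem{Ho} D. Hoff, Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data, J. Differential Equations 120 (1995).
\bibitem{HL} X. Huang and J. Li, Existence and blowup behavior of global strong solutions to the two-dimensional barotropic compressible Navier--Stokes system with vacuum and large initial data, J. Math. Pures Appl. 106 (2016).
\bibitem{HLX} X. Huang, J. Li and Z. Xin, Blowup criterion for viscous baratropic flows with vacuum states, Comm. Math. Phys. 301 (2011).
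\bibitem{Hu} C. Hunter, On the collapse of an empty cavity in water, J. Fluid Mech. 8 (1960).
\bibitem{KS} A. V. Kazhikhov and V. V. Shelukhin, Unique global solution with respect to time of initial-boundary value problems for one-dimensional equations of a viscous gas, J. Appl. Math. Mech. 41 (1977).
\bibitem{Li} P.-L. Lions, {\it Mathematical topics in fluid mechanics, Vol. 2}, Oxford University Press, 1998.
\bibitem{Lu} Z. Luo, Local existence of classical solutions to the two-dimensional viscous compressible flows with vacuum, Commun. Math. Sci. 10 (2012).
\bibitem{LX} Z. Luo and Z. Xin, Global well-posedness and blowup behavior of classical solutions with large oscillations and vacuum to the two-dimensional isentropic compressible Navier--Stokes equations, Commun. Math. Sci. 10 (2012).
\bibitem{MN} A. Matsumura and T. Nishida, The initial value problem for the equations of motion of viscous and heat-conductive gases, J. Math. Kyoto Univ. 20 (1980).
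\bibitem{MRRS} F. Merle, P. Rapha\"el, I. Rodnianski and J. Szeftel, On the implosion of a compressible fluid I and II, Ann. of Math. 196 (2022).
\bibitem{Na} J. Nash, Le probl\`eme de Cauchy pour les \'equations diff\'erentielles d'un fluide g\'en\'eral, Bull. Soc. Math. France 90 (1962).
\bibitem{No} W. F. Noh, Errors for calculations of strong shocks using an artificial viscosity and an artificial heat flux, J. Comput. Phys. 72 (1987).
\bibitem{SS} R. Salvi and I. Stra\v{s}kraba, Global existence for viscous compressible fluids and their behavior as $t\to\infty$, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 40 (1993).
\bibitem{SWZ} Y. Sun, C. Wang and Z. Zhang, A Beale--Kato--Majda blow-up criterion for the 3-D compressible Navier--Stokes equations, J. Math. Pures Appl. 95 (2011).
\bibitem{SZ} Y. Sun and Z. Zhang, A blow-up criterion of strong solutions to the 2D compressible Navier--Stokes equations, Sci. China Math. 54 (2011).
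\bibitem{Va} V. A. Vaigant, An example of the nonexistence with respect to time of the global solution of the Navier--Stokes equations for a compressible viscous barotropic fluid, Dokl. Akad. Nauk 339 (1994).
\bibitem{VK} V. A. Vaigant and A. V. Kazhikhov, On existence of global solutions to the two-dimensional Navier--Stokes equations for a compressible viscous fluid, Siberian Math. J. 36 (1995).
\bibitem{Xi} Z. Xin, Blowup of smooth solutions to the compressible Navier--Stokes equation with compact density, Comm. Pure Appl. Math. 51 (1998).
\bibitem{XZ} L. Xu and X. Zhong, Scaling-invariant conditions for two-dimensional compressible Navier--Stokes equations, arXiv:2611.30606.
\end{thebibliography}
\end{document}
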